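# Gromov ellipticity of algebraic and locally Stein Oka manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an Oka manifold is elliptic whenever it admits a Stein immersion into a smooth algebraic variety. This contains the theorem of Kusakabe and Matsumura on weakly pseudoconvex manifolds with a positive line bundle, and it requires neither of their two hypotheses. In particular, every smooth complex algebraic variety that is Oka is elliptic. For domains in Stein manifolds our hypothesis is also necessary: such a domain is elliptic if and only if it is Oka and is the complement of an analytic set in its envelope of holomorphy.

## 1. Introduction

A *spray* on a complex manifold $X$ is a holomorphic map $s:E\to X$, defined on the total space of a holomorphic vector bundle over $X$, with $s(0_x)=x$. It is *dominating at $x$* if $ds_{0_x}(E_x)=T_xX$. The manifold is *elliptic* if some spray is dominating everywhere. Gromov [Gro] proved that elliptic manifolds are Oka and asked about the converse.

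### Previous results

The converse holds for Stein manifolds (Gromov [Gro]) and for projective manifolds (Forstnerič and Lárusson [FL]). The most general result known to us contains both.

**Theorem** (Kusakabe and Matsumura [KM]). *Every weakly pseudoconvex Oka manifold admitting a positive line bundle is elliptic.*

Some hypothesis is needed, since there are nonelliptic Oka domains in $\mathbb C^n$ [K1] and nonelliptic compact Kähler Oka manifolds [KM].

In the other direction, Kusakabe [K3] proved that elliptic domains are locally pseudoconvex after removal of the poles of certain meromorphic functions. He deduced that a domain $\Omega=\operatorname{int}\overline\Omega$ in a Stein manifold is elliptic if and only if it is Oka and Stein. He asked whether every elliptic domain in a Stein manifold carries a complete Kähler metric [K3, Problem 1.4].

### New results

A *Stein immersion* of $X$ is a holomorphic immersion $\iota:X\to V$ into a smooth algebraic variety that is covered by Zariski open sets with Stein (possibly empty) preimages. We do not require $\iota$ to be proper or injective, or $V$ to be quasi-projective.

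**Theorem A.** *Every Oka manifold $X$ admitting a Stein immersion $\iota:X\to V$ is elliptic. The spray bundle can be chosen to be a direct sum of line bundles $K_X^{a}\otimes\iota^*N$, with $a\in\mathbb Z$ and $N$ an algebraic line bundle on $V$.*

**Corollary 1.1.** *The Oka property and ellipticity are equivalent for:*

1. *weakly pseudoconvex manifolds with a positive line bundle;*
2. *smooth algebraic varieties, in particular quasi-projective manifolds;*
3. *locally Stein domains in, or Riemann domains over, smooth algebraic varieties;*
4. *the complement, in any of these manifolds, of the common zero set of finitely many holomorphic sections of a line bundle. This includes complements of closed analytic subsets in Stein manifolds.*

Case 1 is the theorem of [KM], which we do not use. The other cases go beyond both of its hypotheses. For example, an abelian variety of dimension at least two with a nonempty finite set removed is Oka [F1] and is not weakly pseudoconvex; by case 2 it is elliptic. Case 2 also covers complete nonprojective varieties, which have no positive line bundle.

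The Oka property is Zariski local [K2]. Hence holomorphic ellipticity of smooth algebraic varieties is Zariski local too.

**Theorem B.** *Let $\Omega$ be a domain in a Stein manifold, and let $S\supset\Omega$ be its envelope of holomorphy. The following are equivalent.*

1. *$\Omega$ is elliptic.*
2. *$\Omega$ is Oka and $S\setminus\Omega$ is an analytic subset of $S$.*
3. *$\Omega$ is Oka and admits a Stein immersion.*
4. *$\Omega$ admits a dominating spray on a trivial bundle.*

Complements of analytic sets in Stein manifolds carry complete Kähler metrics [Gra]. So Kusakabe's question has a positive answer.

**Corollary 1.2.** *Every elliptic domain in a Stein manifold admits a complete Kähler metric.*

For general manifolds the hypothesis of Theorem A is not necessary, as nonalgebraic tori show.

### Method

Gromov [Gro, 3.5.B] extends an *algebraic* spray across a divisor by multiplying the fibre variable by a high power of the equation of the divisor. A holomorphic spray may grow too fast for this to work. Our main analytic result, Theorem 3.1, produces entire sprays with a polynomial estimate that makes the extension possible. We then compose the extended sprays, following the idea of Kaliman and Zaidenberg [KZ] in the algebraic case.

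The gluing of sprays is modelled on [F2, Chapter 5]. The use of weighted $L^2$ estimates for it is suggested by [KM], and Lipschitz weights of the kind we use appear in [Fe]. In Theorem B, the selection of finitely many restricted sprays by conditions on Taylor coefficients is a variant of [K3, Section 3].

## 2. Conventions and tools

Manifolds are connected, second countable and of positive dimension. Algebraic varieties are complex, irreducible and separated. On $\mathbb C^k$, $\|\cdot\|$ is the Euclidean norm and $|\cdot|$ is the maximum norm. We write psh for plurisubharmonic. Besides basic Stein theory we use the following results.

**(T1)** Let $Y$ be Oka and $Z$ a Stein manifold. Let $K\subset Z$ be compact and $\mathcal O(Z)$-convex, and let $Z'\subset Z$ be a closed complex submanifold. A continuous map $Z\to Y$ that is holomorphic near $K\cup Z'$ is a uniform limit on $K$ of holomorphic maps $Z\to Y$ with the same 1-jet along $Z'$ [F2, Theorem 5.4.4 and Section 5.15]. A holomorphic fibre bundle with Oka base and Oka fibre has Oka total space [F2, Theorem 5.6.5].

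**(T2)** Let $U$ be Stein and $p:U\to\mathbb C^n$ a local biholomorphism. Let $\delta(x)$ be the supremum of the radii of univalent balls centred at $x$. For $\|z\|<\delta(x)$, write $x+z$ for the point of such a ball lying over $p(x)+z$. By Oka's lemma, $-\log\delta$ is continuous and psh, unless $U=\mathbb C^n$ and $\delta\equiv\infty$.

Give $U$ the pulled back Euclidean metric. Let $\psi$ be psh and let $\omega$ be a smooth $\bar\partial$-closed $(0,1)$-form. If the right side below is finite, then $\bar\partial u=\omega$ has a smooth solution with
$$\int_U|u|^2e^{-\psi}(1+\|p\|^2)^{-2}\le C_n\int_U\|\omega\|^2e^{-\psi}.\tag{1}$$
The minimal solution is linear in $\omega$. This is Hörmander's estimate [H, Theorem 4.4.2]. For Riemann domains it follows from the $L^2$ existence theorem of [D] with the weight $\psi+2\log(1+\|p\|^2)$.

**(T3)** A locally Stein Riemann domain over a Stein manifold is Stein [DG]. Here *locally Stein* means that every point of the base has a neighbourhood with Stein preimage. In particular, the complement of a hypersurface in a Stein manifold is Stein.

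**(T4)** A domain $\Omega$ in a Stein manifold is an open subset of a Stein manifold $S$, its envelope of holomorphy, such that restriction $\mathcal O(S)\to\mathcal O(\Omega)$ is bijective [R]. Every meromorphic function on $\Omega$ extends meromorphically to $S$ [KS].

## 3. Entire sprays with a polynomial estimate

Let $(U,p)$ be as in (T2). A *gauge* is a continuous function $d:U\to(0,1]$ such that

- **(G1)** $-\log d$ is a psh exhaustion function;
- **(G2)** $d\le\delta$, and $|d(x+z)-d(x)|\le\|z\|$ for $\|z\|<d(x)/2$;
- **(G3)** $d^2\le(1+\|p\|^2)^{-1}$.

Fix a gauge and put
$$T(\lambda,R)=\{(x,v)\in U\times\mathbb C^m:|v|<R\,d(x)^\lambda\}.$$

**Theorem 3.1.** *Let $Y$ be an Oka manifold of dimension $m$. Let $f:T(1,1)\to Y$ be holomorphic, with $f(x,\cdot)$ injective for every $x$. Then there is a holomorphic map $s:U\times\mathbb C^m\to Y$, with the same 1-jet as $f$ along $U\times\{0\}$, such that*
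$$s(x,v)\in\{f(x,w):|w|\le2|v|\}\qquad\text{whenever }|v|<\tfrac14d(x)^{n+3}.\tag{2}$$

We first prove a splitting lemma. The notation $c=O(|v|^2)$ means that the Taylor series of $c$ in $v$ has no terms of degree less than two.

**Lemma 3.2.** *Fix $\Lambda\ge n+2$ and $R,\tau,\varepsilon>0$. Put*
$$r=Rd^\Lambda,\qquad A=\{d<2\tau\},\qquad B=\{d>\tau\},\qquad W=A\cap B.$$
*There is $\eta>0$ with the following property. Let $c$ be a holomorphic $\mathbb C^m$-valued map on $\{x\in W,\ |v|<3r(x)\}$ with $|c|\le\eta$ and $c=O(|v|^2)$. Then there are holomorphic maps $a$ on $\{x\in A,\ |v|<r(x)\}$ and $b$ on $\{x\in B,\ |v|<r(x)\}$, both $O(|v|^2)$ and bounded by $\varepsilon|v|$, such that over $W$*
$$a(x,v)-b(x,v)=c\bigl(x,v+b(x,v)\bigr).\tag{3}$$

*Proof.* We may assume $W\ne\emptyset$. By (G1), $W$ is relatively compact, so $r_0=\inf_Wr>0$. Constants $C$ below depend only on the fixed data.

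*Step 1: additive splitting.* Choose a smooth $\chi:U\to[0,1]$ equal to $0$ near $\{d\le\tau\}$ and to $1$ near $\{d\ge2\tau\}$. Let $k\ge2$ and let $h\in\mathcal O(W)$ be bounded. Let $u$ be the minimal solution of $\bar\partial u=h\bar\partial\chi$ on $U$ in (1), for the psh weight
$$\psi=-2\bigl(\Lambda(k-1)-n-2\bigr)\log d.$$
By (1) and (G3),
$$\int_U|u|^2r^{2k-2}d^{-2n}\le C\int_W|h|^2r^{2k-2},$$
with $C$ independent of $k$. Put
$$P_kh=\chi h-u\in\mathcal O(A),\qquad Q_kh=(\chi-1)h-u\in\mathcal O(B).$$
These functions satisfy the same integral estimate on $A$ and $B$ respectively, and $P_kh-Q_kh=h$ on $W$.

Consider the ball of radius $d(x)/(4k)$ about $x$. By (G2), its points $y$ satisfy $|d(y)/d(x)-1|\le1/(4k)$. Hence
$$r(y)^{k-1}\ge(3/4)^\Lambda r(x)^{k-1}.$$
The ball lies in $A$ if $d(x)\le3\tau/2$, and in $B$ if $d(x)\ge3\tau/2$. Apply the mean value inequality to $P_kh$ in the first case and to $Q_kh$ in the second. At the remaining points use $P_kh-Q_kh=h$. This gives
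$$\sup_A|P_kh|r^{k-1}+\sup_B|Q_kh|r^{k-1}\le C\Bigl(\sup_W|h|r^k+k^n\|hr^k\|_{L^2(W)}\Bigr),\tag{4}$$
again with $C$ independent of $k$.

*Step 2: a Banach algebra.* Let $\mathcal B$ be the Banach space of series $h=\sum_{\mu\in\mathbb N^m}h_\mu(x)v^\mu$ with $h_\mu\in\mathcal O(W)$ and
$$N(h)=\sum_\mu\Bigl(\sup_W|h_\mu|r^{|\mu|}+|\mu|^n\|h_\mu r^{|\mu|}\|_{L^2(W)}\Bigr)<\infty.$$
Here $|\mu|=\sum\mu_i$. Since $(k+l)^n\le2^n(k^n+l^n)$, we have $N(hh')\le2^nN(h)N(h')$. For vectors we take the maximum of the norms of the components.

Let $\mathcal B_2$ be the closed subspace of series that are $O(|v|^2)$. For $h\in\mathcal B_2$ put
$$Ph=\sum_\mu(P_{|\mu|}h_\mu)v^\mu,\qquad Qh=\sum_\mu(Q_{|\mu|}h_\mu)v^\mu.$$
By (4), these series converge normally for $|v|<r(x)$ over $A$ and $B$ respectively, and
$$|Ph|,\ |Qh|\le CN(h)|v|,\qquad N(Qh|_W)\le CN(h).\tag{5}$$
The last inequality also uses the integral estimate of Step 1. Over $W$ we have $Ph-Qh=h$.

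*Step 3: a fixed point.* Put $c_\nu=\partial_v^\nu c/\nu!$. Cauchy's estimates give $|c_\nu|\le\eta r_0^{-|\nu|}$ for $|v|<2r(x)$. A second application gives $N(c_\nu)\le C\eta r_0^{-|\nu|}$. Thus on the ball $N(b)\le2^{-n-1}r_0$ of $\mathcal B_2^m$, the series
$$\Phi(b)=\sum_\nu c_\nu b^\nu=c(x,v+b)$$
converges and defines a map into $\mathcal B_2^m$ whose norm and Lipschitz constant are at most $C\eta$.

For small $\eta$, the map $b\mapsto Q\Phi(b)|_W$ is therefore a contraction of this ball into itself. Let $b_*$ be its fixed point, and put $a=P\Phi(b_*)$ and $b=Q\Phi(b_*)$. Then (3) holds, and (5) gives $|a|,|b|\le C\eta|v|$. ∎

*Proof of Theorem 3.1.* Fix a complete Riemannian metric on $Y$. For $j\ge0$ put
$$\lambda_j=n+3-2^{-j},\qquad R_j=j+1,\qquad t_j=\tfrac14+2^{-j-2},\qquad M_j=2-2^{-j}.$$
We construct holomorphic maps $f_j:T(\lambda_j,R_j)\to Y$, with the same 1-jet as $f$ along $U\times\{0\}$, such that
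$$f_j(x,v)=f\bigl(x,\alpha_j(x,v)\bigr),\qquad|\alpha_j(x,v)|\le M_j|v|\qquad\text{on }T(\lambda_j,t_j).\tag{6}$$
The map $(x,w)\mapsto(x,f(x,w))$ is an open embedding, so $\alpha_j$ is automatically holomorphic and equals $v+O(|v|^2)$. Let $f_0$ be the restriction of $f$.

Suppose that $f_j$ is given. By (6) and Cauchy's estimates, there is $\kappa\in(0,1/8)$, depending only on $m$, such that $f_j(x,\cdot)$ is injective on $|v|<\kappa d(x)^{\lambda_j}$. Put $r=R_{j+1}d^{\lambda_{j+1}}$. Because $\lambda_{j+1}>\lambda_j$, we can choose $0<\tau<1/(j+1)$ with
$$4r\le\kappa d^{\lambda_j}\quad\text{on }\{d\le2\tau\}.\tag{7}$$
So the new tube lies well inside the old one, except over a compact subset of $U$. Let $A,B,W$ be as in Lemma 3.2.

The set
$$K=\{(x,v):d(x)\ge\tau,\ |v|\le\tfrac34R_jd(x)^{\lambda_j}\}$$
is a sublevel set of a continuous psh exhaustion function of $U\times\mathbb C^m$. It is therefore compact and holomorphically convex. Compose $f_j$ with the fibrewise radial retraction onto $\{|v|\le\frac78R_jd^{\lambda_j}\}$ and apply (T1). We obtain a holomorphic map $g:U\times\mathbb C^m\to Y$ that has the same 1-jet as $f$ along $U\times\{0\}$ and is as close to $f_j$ on $K$ as we wish.

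By (7), the compact set $\{\tau\le d\le2\tau,\ |v|\le3r\}$ lies in $K\cap T(\lambda_j,\kappa)$. On it we can therefore write
$$g(x,v)=f_j\bigl(x,v+c(x,v)\bigr),$$
where $c=O(|v|^2)$ is as small as we wish. Given $\varepsilon\in(0,1/2)$, choose $g$ so that Lemma 3.2 applies. On $T(\lambda_{j+1},R_{j+1})=\{|v|<r\}$ define
$$f_{j+1}(x,v)=\begin{cases}f_j(x,v+a(x,v)),&x\in A,\\ g(x,v+b(x,v)),&x\in B.\end{cases}$$
The first expression is defined by (7), and the two agree over $W$ by (3). The 1-jet along $U\times\{0\}$ is unchanged.

If $\varepsilon$ is small and $g$ is close to $f_j$ on $K$, then $f_{j+1}$ is uniformly as close to $f_j$ as we wish on
$$K_j=\{x\in B,\ |v|\le\tfrac12R_jd(x)^{\lambda_{j+1}}\}.$$
We require in particular that their distance there be less than $2^{-j}$.

We now check (6) for $j+1$. Over $A$, take $\alpha_{j+1}=\alpha_j(x,v+a)$. It is bounded by $M_j(1+\varepsilon)|v|$, which is at most $M_{j+1}|v|$ for small $\varepsilon$.

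The part of $T(\lambda_{j+1},t_{j+1})$ over $B$ lies in $K_j$ and is relatively compact in $T(\lambda_j,t_j)$. For close enough approximation, $\alpha_{j+1}$ therefore exists there and is uniformly as close to $\alpha_j$ as we wish. Both maps vanish at $v=0$, and the fibre radii over $B$ are bounded below. The Schwarz lemma then gives $|\alpha_{j+1}-\alpha_j|\le(M_{j+1}-M_j)|v|$. This completes the induction.

Every compact subset of $U\times\mathbb C^m$ lies in $K_j$ for all large $j$. So $f_j$ converges locally uniformly to a holomorphic map $s$ with the required 1-jet. Since $T(n+3,1/4)\subset T(\lambda_j,t_j)$ for all $j$, (6) implies (2). ∎

## 4. Extending sprays across a divisor

Let $X$ be a manifold of dimension $n$ and $\sigma\not\equiv0$ a holomorphic section of a line bundle $L$. Put $D=\{\sigma=0\}$ and $U=X\setminus D$. Give all line bundles on $X$ arbitrary smooth Hermitian metrics.

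A function $g$ on $U$ is *moderate* if there is one integer $k$ such that $|\sigma|^kg$ is bounded on $U\cap K$ for every compact $K\subset X$. A holomorphic frame $e$ over $U$ of a line bundle on $X$ is *moderate* if $|e|$ and $1/|e|$ are.

We call $(\sigma,p)$ a *Stein chart* if $U$ is Stein, $p:U\to\mathbb C^n$ is a local biholomorphism with moderate components, and $dp_1\wedge\dots\wedge dp_n$ is a moderate frame of $K_X$. Fix a Stein chart.

**Lemma 4.1.** *There is an integer $k$ with the following property. Let $x_0\in D$, and fix coordinates on $X$ near $x_0$. If $x\in U$ is close enough to $x_0$ and $\epsilon=|\sigma(x)|$, then $\delta(x)\ge\epsilon^k$. For $\|z\|<\epsilon^k$, the point $y=x+z$ satisfies, in these coordinates,*
$$\|y-x\|\le\epsilon^{2-k}\|z\|,\qquad\epsilon/2\le|\sigma(y)|\le2\epsilon.$$

*Proof.* The function $|\sigma|$ is locally Lipschitz, and $\epsilon\to0$ as $x\to x_0$. So $\epsilon/2\le|\sigma|\le2\epsilon$ on the coordinate ball of radius $2\epsilon^2$ about $x$.

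By moderateness, Cauchy's estimates and Cramer's rule, the operator norms of $(dp)^{-1}$ and $d^2p$ are at most $\epsilon^{-l}$ on the ball of radius $\epsilon^2$. Here $l\ge2$ is independent of $x_0$, because constants depending on $x_0$ can be absorbed into one further factor $\epsilon^{-1}$.

On the ball of radius $\epsilon^{2l}/2$ we then have $\|dp(x)^{-1}dp-I\|\le1/2$. By the contraction principle, $p$ has a local inverse on the ball of radius $\epsilon^{3l}/4$ about $p(x)$, with Lipschitz constant $2\epsilon^{-l}$. Take $k=3l+1$. ∎

**Lemma 4.2.** *There is a gauge $d$ on $(U,p)$ such that $1/d$ is moderate.*

*Proof.* We first construct a continuous psh exhaustion function $\rho$ with $e^\rho$ moderate. This needs an argument because $p$ may have infinite fibres.

Let $\mathcal H$ be the Hilbert space of $F\in\mathcal O(U)$ with
$$\|F\|_{\mathcal H}^2=\int_U|F|^2(1+\|p\|^2)^{-n-2}<\infty.$$
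By Lemma 4.1 and the mean value inequality, there is $l$ such that $|\sigma^lF|\le C_K\|F\|_{\mathcal H}$ on $U\cap K$ for each compact $K\subset X$. Thus $\sigma^lF$ extends to a holomorphic section of $L^l$.

For an orthonormal basis $(F_j)$ we get $\sum_j|\sigma^lF_j|^2\le C_K^2$ on $K$. Integrating over a larger compact set and using the mean value inequality gives $\sum_j\sup_K|\sigma^lF_j|^2<\infty$. By a diagonal argument there are $c_j\ge1$, tending to infinity if $\dim\mathcal H=\infty$, such that $\sum_jc_j\sup_K|\sigma^lF_j|^2<\infty$ for every $K$. Put
$$\rho=\max\Bigl\{-\log\delta,\ \log(1+\|p\|^2),\ \log\Bigl(1+\sum_jc_j|F_j|^2\Bigr)\Bigr\}.$$
This function is continuous and psh, and $e^\rho$ is moderate.

Suppose that $\rho$ is bounded on a sequence $(x_i)$ with no accumulation point in $U$. After passing to a subsequence, there are $z_0\in\mathbb C^n$ and $\beta>0$ with
$$p(x_i)\to z_0,\qquad\|p(x_i)-z_0\|<\beta,\qquad\delta(x_i)\ge4\beta.$$
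The points $y_i=x_i+(z_0-p(x_i))$ lie over $z_0$. We may assume that they are distinct, since otherwise $(x_i)$ would accumulate. The univalent balls of radius $3\beta$ about them are then disjoint.

Transplant one fixed cut-off function, equal to $1$ near the centre, to the $i$-th ball, and call it $\chi_i$. Solve $\bar\partial u_i=\bar\partial\chi_i$ by (1) with $\psi=2n\log\|p-z_0\|$. The weight forces $u_i$ to vanish on $p^{-1}(z_0)$. The functions $G_i=\chi_i-u_i$ form a bounded sequence in $\mathcal H$, with $G_i(y_i)=1$ and $G_i(y_{i'})=0$ for $i'\ne i$.

The mean value inequality and Cauchy's estimates give
$$|G_i(x_{i'})-G_i(y_{i'})|\le C\|p(x_{i'})-z_0\|\quad\text{for all }i,i'.$$
Hence $|G_i(x_i)-G_i(x_{i'})|\ge1/2$ for large $i\ne i'$. For large $i$, the vectors $(F_j(x_i))_j\in\ell^2$ are therefore uniformly separated. But they lie in a compact set of the form $\{\sum c_j|a_j|^2\le C\}$. This contradiction shows that $\rho$ is an exhaustion function.

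Now $\{(x,t)\in U\times\mathbb C:|t|<e^{-\rho(x)}\}$ is a Stein Riemann domain over $\mathbb C^{n+1}$. Let $d(x)$ be its boundary distance at $(x,0)$. Then $-\log d$ is psh by Oka's lemma, $d$ has the Lipschitz property in (G2), and $d\le e^{-\rho}$. So $d$ is a gauge.

In the notation of Lemma 4.1, there is $k'\ge k$, independent of $x_0$, such that $e^{-\rho(x+z)}\ge\epsilon^{k'}$ for $\|z\|<\epsilon^k$ and $x$ near $x_0$. Thus $d(x)\ge\epsilon^{k'}$, and $1/d$ is moderate. ∎

**Proposition 4.3.** *Suppose that $X$ is Oka. Let $M_1,\dots,M_q$ be line bundles on $X$ with moderate frames $e_1,\dots,e_q$ over $U$. For large $J$, the bundle $\pi:E=(L^{-J})^{\oplus n}\to X$ carries a spray $S$ that is dominating at every point of $U$. Moreover, there are holomorphic isomorphisms $\Phi_a:\pi^*M_a\to S^*M_a$ equal to the identity along the zero section.*

*Proof.* Let $Y\to X$ be the bundle with fibres $\prod_a(M_{a,x}\setminus\{0\})$. It is Oka by (T1). Take the gauge of Lemma 4.2. For $(w,t)\in\mathbb C^n\times\mathbb C^q$ with $|(w,t)|<d(x)$, put
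$$f(x;w,t)=\bigl(\exp(t_a)\,e_a(x+w/n)\bigr)_{a=1}^q\in Y_{x+w/n}.$$
This map is injective in $(w,t)$. Let $s:U\times\mathbb C^{n+q}\to Y$ be given by Theorem 3.1.

For $x\in U$ and $\xi\in E_x$ we have $\sigma(x)^J\xi\in\mathbb C^n$. Let $S(\xi)\in X$ be the base point of $s(x;\sigma(x)^J\xi,0)$, and let $\Phi_a(\xi)$ send $e_a(x)$ to its $a$-th component. Over $U$ these maps are holomorphic, and they have the required properties by the 1-jet condition.

Over $D$ put $S=\pi$ and $\Phi_a=\mathrm{id}$. By Riemann's extension theorem, it suffices to prove continuity at the points of $\pi^{-1}(D)$.

Let $\xi\in E_x$, with $x\in U$, tend to a point over $x_0\in D$, and put $\epsilon=|\sigma(x)|$. Then $|\sigma(x)^J\xi|=O(\epsilon^J)$. Since $1/d$ is moderate, (2) eventually applies, provided that $J$ exceeds a bound independent of $x_0$. It gives
$$S(\xi)=y=x+z,\qquad\Phi_a(\xi)e_a(x)=\exp(t_a)e_a(y),\qquad\|z\|+|t|=O(\epsilon^J).$$
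For $J>k$, Lemma 4.1 gives $\|y-x\|=O(\epsilon^{J+2-k})$. So $S(\xi)\to x_0$.

Trivialize $M_a$ near $x_0$, so that $e_a$ becomes a function. On the coordinate ball of radius $\epsilon^2$ about $x$, both $1/e_a$ and $de_a$ are $O(\epsilon^{-l})$, with $l$ independent of $x_0$. For $J>k+2l$ it follows that
$$\Phi_a(\xi)=\exp(t_a)\,e_a(y)/e_a(x)\longrightarrow1.\qquad\blacksquare$$

## 5. Proof of Theorem A and Corollary 1.1

*Proof of Theorem A. Step 1: a finite cover by Stein charts.* Suppose that $V'\subset V$ is Zariski open with Stein preimage and that $W\subset V'$ is affine open. Then $\iota^{-1}(W)$ is Stein, because the graph of $\iota$ embeds it as a closed submanifold of $\iota^{-1}(V')\times W$.

So $V$ has a finite cover by nonempty affine open sets $V_a$ with Stein preimages. As $V$ is smooth and separated, $V\setminus V_a$ is the support of an effective Cartier divisor. It is thus the zero set of a regular section $\tau_a$ of an algebraic line bundle $N_a$.

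Cover each $V_a$ by finitely many sets $W=\{h\ne0\}$, with $h$ regular on $V_a$, on which all the bundles $N_b$ are algebraically trivial. Fix one such $W$. For large $l$, the product $\tau=h\tau_a^l$ is a regular section of $N_a^l$ on $V$, and $W=\{\tau\ne0\}$.

Choose regular functions $w_1,\dots,w_e$ that embed $W$ in affine space. Let $I$ be a set of $n=\dim X$ indices. Choose $l'$ so large that $\tau^{l'-1}\bigwedge_{i\in I}dw_i$ extends regularly to $V$, and put
$$\sigma=\iota^*\Bigl(\tau^{l'}\bigwedge_{i\in I}dw_i\Bigr)\in H^0\bigl(X,K_X\otimes\iota^*N_a^{ll'}\bigr),\qquad p=(w_i\circ\iota)_{i\in I}.$$
Discard the cases where $\sigma\equiv0$.

The set $U=\{\sigma\ne0\}$ consists of the points of $\iota^{-1}(W)$ at which $p$ is a local biholomorphism. It is Stein by (T3). Since $\iota$ is an immersion, the finitely many sets $U$ obtained in this way cover $X$.

Locally on $X$ we have $|\sigma|\le C|\iota^*\tau|$, so $1/|\iota^*\tau|$ is moderate. Every regular section over $W$ of an algebraic line bundle on $V$ extends to $V$ after multiplication by a power of $\tau$. Hence the components of $p$ are moderate, and each $\iota^*N_b$ has a moderate frame. The frame $dp_1\wedge\dots\wedge dp_n=\sigma/(\iota^*\tau)^{l'}$ of $K_X$ is moderate too. So $(\sigma,p)$ is a Stein chart.

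*Step 2: composition.* Number the charts $1,\dots,k$. Apply Proposition 4.3 to each of them, with the line bundles $K_X$ and all $\iota^*N_b$. We obtain sprays $S_i:E_i\to X$ such that at each point of $X$ at least one is dominating.

Each $E_j$ is a direct sum of tensor products of powers of these line bundles. So the proposition also gives linear isomorphisms
$$\Theta_i(\xi):(E_{i+1}\oplus\dots\oplus E_k)_x\to(E_{i+1}\oplus\dots\oplus E_k)_{S_i(\xi)}\qquad(\xi\in E_{i,x}),$$
which depend holomorphically on $\xi\in E_i$ and equal the identity for $\xi=0_x$.

Define sprays $s_i$ on $E_i\oplus\dots\oplus E_k$ by descending induction:
$$s_k=S_k,\qquad s_i(\xi,\xi')=s_{i+1}\bigl(\Theta_i(\xi)\xi'\bigr).$$
Then $s_i(\xi,0)=S_i(\xi)$ and $s_i(0,\xi')=s_{i+1}(\xi')$. So $s_1$ restricts to $S_i$ on each summand $E_i$, and is therefore dominating everywhere. ∎

*Proof of Corollary 1.1.* We exhibit a Stein immersion in each case.

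1. Takayama [T] proved that such a manifold has an injective holomorphic immersion into some $\mathbb P^N$. On the preimage of a standard affine chart, add the squared norm of the affine coordinates to a smooth psh exhaustion function of $X$. The sum is a strictly psh exhaustion function, so this preimage is Stein.
2. Use the identity map.
3. Use the projection to the variety, and apply (T3) over affine open sets.
4. Let $\iota:X\to V$ be a Stein immersion and let $h_0,\dots,h_k$ be the sections. Off their common zero set, $(\iota,[h_0:\dots:h_k])$ is a Stein immersion into $V\times\mathbb P^k$, by (T3). Finally, a closed analytic subset of a Stein manifold is the common zero set of finitely many holomorphic functions. ∎

## 6. Proof of Theorem B

Embed $S$ as a closed submanifold of $\mathbb C^q$, and put $n=\dim S$.

Assume (2), and write $S\setminus\Omega=\{h_0=\dots=h_k=0\}$ with $h_i\in\mathcal O(S)$. As above we obtain a Stein immersion $\Omega\to\mathbb C^q\times\mathbb P^k$, which gives (3).

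Every algebraic line bundle on $\mathbb C^q\times\mathbb P^k$ is a power of $\mathcal O(1)$, and so pulls back to a trivial bundle. The spray bundle of Theorem A is therefore the restriction of a vector bundle on $S$. Such a bundle is a quotient of a trivial bundle, which gives (4).

The implication (3)⇒(1) is Theorem A, and (4)⇒(1) is trivial. Elliptic manifolds are Oka, so it remains to prove that $S\setminus\Omega$ is analytic when $\Omega$ is elliptic.

### 6.1. Existential sets

A subset of a complex manifold $N$ is *existential* if it is the set of points at which a given system of polynomial equations has a complex solution. The system has finitely many unknowns $w$, coefficients in $\mathcal O(N)$, and possibly infinitely many equations. A condition that finitely many polynomials $F_i$ do not all vanish is also allowed, since it can be written as $\sum w'_iF_i=1$ with new unknowns $w_i'$.

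**Lemma 6.1.**

(a) *Let $\mathcal P\subset N$ be existential and let $Z\subset N$ be an irreducible closed analytic subset. There is $0\ne\eta\in\mathcal O(Z)$ for which one of the following holds. Either $\mathcal P\cap Z\subset\{\eta=0\}$, or the system has a solution $w(z)$ at every $z\in Z$ with $\eta(z)\ne0$, and these solutions can be chosen so that $\eta w$ is locally bounded on $Z$.*

(b) *If an open subset of $N$ is a countable union of existential sets, then its complement is analytic.*

*Proof.* (a) Let $\mathbb K$ be the fraction field of the integral domain $R=\mathcal O(Z)$. If the equations generate the unit ideal of $\mathbb K[w]$, then clearing denominators gives the first alternative.

Otherwise, by the Nullstellensatz, they have a solution $\omega$ in the algebraic closure of $\mathbb K$. Choose $0\ne\eta\in R$ such that each $\eta\omega_i$ is integral over $R$. If $\eta(z)\ne0$, evaluation at $z$ extends from $R[1/\eta]$ to a homomorphism from the integral extension $R[1/\eta][\omega]$ to $\mathbb C$. The image $w(z)$ of $\omega$ is a solution. Each $\eta(z)w_i(z)$ is a root of a fixed monic polynomial with holomorphic coefficients, so it is locally bounded.

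(b) Let $F$ be the complement, and let $Z$ be the smallest closed analytic set containing $F$. Suppose that an irreducible component $Z_0$ of $Z$ meets the open set. By Baire's theorem, the first alternative of (a) cannot hold on $Z_0$ for all of the countably many existential sets. So $F\cap Z_0$ lies in a proper analytic subset of $Z_0$. This contradicts the minimality of $Z$. Hence $F=Z$. ∎

Let $s:E\to\Omega$ be a dominating spray, with $E$ of rank $r$. We will show that $\Omega$ is, locally in $S$, a countable union of existential sets. We do not extend $E$ to $S$. Instead we extend finitely many parametrizations of the maps $s|_{E_x}$.

### 6.2. A finitely valued spray

For a linear isomorphism $g:\mathbb C^r\to E_x$, let $\Psi(g):\mathbb C^r\to\mathbb C^q$ be the entire map $v\mapsto s(gv)-x$. Its scalar Taylor coefficients $c_1,c_2,\dots$ are holomorphic functions on the frame bundle of $E$. A coefficient of $v^\mu$ is a polynomial of degree at most $|\mu|$ along the fibres.

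Let $e$ be the maximal dimension of the span of the fibre differentials of the $c_i$ at a point. Renumber so that the fibre differentials of $c_1,\dots,c_e$ are independent at some frame $g_0$. Let $\Sigma$ be the set of frames $g$ at which they are independent and $c_i(g)=c_i(g_0)$ for $i\le e$.

Then $\Sigma$ is smooth and $\Sigma\to\Omega$ is a submersion. By the maximality of $e$, all $c_i$ are locally constant on each fibre $\Sigma_x$, and hence so is $\Psi$. By Bézout's theorem, the number of components of $\Sigma_x$ is bounded independently of $x$. Therefore
$$m=\max_{x\in\Omega}\#\Psi(\Sigma_x)$$
is finite and positive.

Choose a finite linear combination $\theta$ of the $c_i$ that takes $m$ distinct values on some $\Sigma_x$. Let $\Omega^\circ$ be the set of all $x$ for which it does so. This set is nonempty, and it is open because $\Sigma\to\Omega$ is a submersion. It is existential in every ball over which $E$ is trivial. By Lemma 6.1(b), $\Omega\setminus\Omega^\circ$ is a nowhere dense analytic subset of $\Omega$.

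For $x\in\Omega^\circ$ choose $g_1,\dots,g_m\in\Sigma_x$ with distinct values $\theta_i=\theta(g_i)$, and put
$$P^0(x,T)=\prod_i(T-\theta_i),\qquad G^0(x,T,v)=\sum_i\Psi(g_i)(v)\prod_{j\ne i}(T-\theta_j).$$
By the maximality of $m$, these expressions do not depend on the choice. They are holomorphic, since locally the $g_i$ can be chosen to be holomorphic sections of $\Sigma$.

Let $\varphi$ range over the scalar coefficients of $P^0$ and $G^0$, expanded in $T$ and $v$. Give the coefficients of $P^0$ the weight $\operatorname{wt}\varphi=1$, and those of $T^iv^\mu$ in $G^0$ the weight $|\mu|\ge1$.

Apply Lemma 6.1(a) to a ball in $\Omega$ over which $E$ is trivial. Since $\Omega^\circ$ is dense, the second alternative holds. So off $\{\eta=0\}$ the $g_i$ can be chosen with $\eta g_i$ locally bounded. Each $\varphi$ is a polynomial in the entries of the $g_i$, with holomorphic coefficients and degree at most $C\operatorname{wt}\varphi$, where $C$ is an integer independent of $\varphi$. By Riemann's extension theorem,
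$$\eta^{C\operatorname{wt}\varphi}\varphi\ \text{ is holomorphic on the ball, for every }\varphi.\tag{8}$$

### 6.3. Extension to the envelope

Note first that *a Stein open subset of $S$ containing $\Omega$ equals $S$*. Indeed, every holomorphic function on its component containing $\Omega$ extends to $S$, so that component has no boundary point.

By (8) and (T4), all $\varphi$ extend meromorphically to $S$. Let $H_1,H_2,\dots$ be the distinct irreducible components of their polar hypersurfaces. Each $H_j$ meets $\Omega$, since $S\setminus H_j$ is Stein. The family $(H_j)$ is locally finite in $\Omega$, since $H_j\cap\Omega\subset\Omega\setminus\Omega^\circ$.

The set of all points of $S$ at which the family is locally finite is
$$\bigcup_J\operatorname{int}\bigcap_{j\ge J}(S\setminus H_j).$$
Pseudoconvexity of open sets in $\mathbb C^n$ is preserved by interiors of intersections and by increasing unions. So this set is locally Stein, hence Stein by (T3), and hence equal to $S$.

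By (8), the pole order of $\varphi$ along $H_j$ is at most $C_j\operatorname{wt}\varphi$, with $C_j$ independent of $\varphi$. Cartan's Theorem A gives $0\ne h\in\mathcal O(S)$ vanishing to order at least $C_j$ along every $H_j$. Then all coefficients of
$$P(x,T)=h^mP^0(x,T/h),\qquad G(x,T,v)=h^{m-1}G^0(x,T/h,hv)$$
are holomorphic on $S$, and $P$ is monic in $T$.

Every compact subset of $S$ lies in the $\mathcal O(S)$-hull of a compact subset of $\Omega$, because $\mathcal O(S)\to\mathcal O(\Omega)$ is an isomorphism of Fréchet algebras. By the maximum principle, the latter compact set can be taken in $\Omega^\circ$. Cauchy's estimates for the coefficients of $G$ therefore pass from $\Omega^\circ$ to $S$. Thus $G$ is holomorphic on $S\times\mathbb C\times\mathbb C^r$.

Let $\Delta\in\mathcal O(S)$ be $h$ times the discriminant of $P$; it is not identically zero. The set
$$S'=\{(x,T):\Delta(x)\ne0,\ P(x,T)=0\}$$
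is a finite unramified cover of $\{\Delta\ne0\}$, possibly disconnected. For $(x,T)\in S'$ put
$$f_{x,T}(v)=x+\frac{G(x,T,v)}{\partial_TP(x,T)}.$$
By construction,
$$\text{if }x\in\Omega^\circ,\text{ then }f_{x,T}=s\circ g\text{ for some isomorphism }g:\mathbb C^r\to E_x.\tag{9}$$
Apply the identity theorem on each component of $S'$. It shows that every $f_{x,T}$ maps $\mathbb C^r$ into $S$, with $f_{x,T}(0)=x$. It also shows that all the maps $f_{x,T}$ are submersions at $0$ when $x$ lies outside a nowhere dense analytic subset of $\{\Delta\ne0\}$. Denote this connected dense open set of points $x$ by $S''$.

If holomorphic maps $\mathbb C^r\to S$ converge locally uniformly to a map $f$ that is a submersion at $0$, then their images eventually contain $f(0)$. Together with (9) and the density of $\Omega^\circ$ in $\Omega$, this shows that $\Omega\cap S''$ is closed in $S''$. Hence $S''\subset\Omega$, and $\Omega^\circ$ is dense in $S$.

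We obtain the following criterion.

**(∗)** *Let $(x_j,T_j)\in S'$ and let $g_j$ be $r\times r$ matrices. If $f_{x_j,T_j}\circ g_j$ converges locally uniformly to a map $f:\mathbb C^r\to S$ that is a submersion at $0$, then $f(0)\in\Omega$.*

Indeed, after small perturbations we may assume $x_j\in\Omega^\circ$. The images then lie in $\Omega$ by (9), and they eventually contain $f(0)$.

### 6.4. Detecting the points of Ω by arcs

Let $N\subset S$ be a coordinate ball, and fix integers $k,l\ge1$ and $\nu\ge0$. For $z\in N$ consider the following finitely many unknowns:

- a vector $u\in\mathbb C^n$;
- the coefficients of a polynomial $T_0(t)$ of degree at most $2\nu$;
- the coefficients of an $r\times r$ matrix Laurent polynomial $g(t)=\sum_{|i|\le k}g_it^i$.

Put $x(t)=z+t^lu$, in the coordinates of $N$. We impose three conditions. The first two are:

**(i)** The coefficient of $t^i$ in $\Delta(x(t))$ is nonzero for some $i\le k$.

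**(ii)** $P(x(t),T_0(t))=O(t^{2\nu+1})$, and $\partial_TP(x(t),T_0(t))=\beta t^\nu+O(t^{\nu+1})$ with $\beta\ne0$.

Under (ii), apply the implicit function theorem at $(t,w)=(0,0)$ to the equation
$$t^{-2\nu}P\bigl(x(t),T_0(t)+t^\nu w\bigr)=0.$$
It gives a unique holomorphic root $T(t)=T_0(t)+O(t^{\nu+1})$ of $P(x(t),\cdot)$. The Taylor coefficients of $T(t)$ are polynomials in the unknowns and $1/\beta$, with coefficients in $\mathcal O(N)$. The same holds for the Laurent coefficients of $1/\partial_TP(x(t),T(t))$, whose denominator has leading term $\beta t^\nu$. Hence it also holds for each coefficient of $t^iv^\mu$ in
$$F(t,v)=f_{x(t),T(t)}\bigl(g(t)v\bigr).$$
By (i), $F$ is holomorphic for small $t\ne0$ and all $v$. The third condition is:

**(iii)** The coefficients of $t^iv^\mu$ in $F$ vanish for all $i<0$ and all $\mu$, and the matrix of coefficients of $t^0v_1,\dots,t^0v_r$ has a nonzero $n\times n$ minor.

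Let $\mathcal P_{k,l,\nu}$ be the set of $z\in N$ for which (i), (ii) and (iii) can be satisfied. Taking $1/\beta$ as one more unknown, we see that this set is existential. We claim that
$$\Omega\cap N=\bigcup_{k,l,\nu}\mathcal P_{k,l,\nu}.\tag{10}$$

Let $z\in\mathcal P_{k,l,\nu}$. By (iii), $F$ extends holomorphically across $t=0$. The map $F(0,\cdot)$ takes values in $S$, sends $0$ to $z$, and is a submersion at $0$. So $z\in\Omega$ by (∗).

Conversely, let $z\in\Omega\cap N$. Trivialize $E$ near $z$, and write $s_x:\mathbb C^r\to\Omega$ for the restriction of $s$ to $E_x$. Choose $u$ such that $z+tu\in\Omega^\circ\setminus\{\Delta=0\}$ for small $t\ne0$. Since $P$ is monic, Puiseux's theorem gives $l$ and a holomorphic root $T(t)$ of $P(x(t),\cdot)$, where $x(t)=z+t^lu$.

Consider the system
$$f_{x(t),T(t)}\circ g=s_{x(t)},\qquad w\det g=1.$$
Comparing Taylor coefficients in $v$ turns it into a system of polynomial equations in $(g,w)$ over the field of meromorphic germs in $t$. By (9), it has a solution for every small $t\ne0$. Its equations therefore do not generate the unit ideal.

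By the Nullstellensatz, the system has a solution in the algebraic closure of this field, which is the field of convergent Puiseux series. After replacing $t$ by a power of $t$ and changing $l$ accordingly, we obtain an invertible meromorphic solution $g_*(t)$.

A sufficiently long truncation of the Laurent series of $g_*$ has the form $g(t)=g_*(t)(I+O(t))$. For this $g$,
$$F(t,v)=s_{x(t)}\bigl((I+O(t))v\bigr).$$
This satisfies (iii), because $s$ is dominating at $z$.

Let $\nu$ be the order of vanishing of $\partial_TP(x(t),T(t))$, and let $T_0$ be the Taylor polynomial of $T$ of degree $2\nu$. Then (ii) holds, and the root it determines is $T$. Finally, choose $k$ large enough to accommodate $g$ and (i). This proves (10).

By (10) and Lemma 6.1(b), $N\setminus\Omega$ is analytic in $N$. Since $N$ was arbitrary, $S\setminus\Omega$ is analytic. This completes the proof of Theorem B. ∎
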